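\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\M{\mathbb{M}}
\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\SO{\operatorname{SO}(3)}
\newcommand\SE{\operatorname{SE}(3)}
\newcommand\id{\operatorname{id}}
\newcommand\sym{\operatorname{sym}}
\newcommand\dist{\operatorname{dist}}
\newcommand\ud{\,\mathrm{d}}
\newcommand\eps{\varepsilon}
\newcommand\cA{\mathcal{A}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cV{\mathcal{V}}

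\title{General homogenization of rods without uniform ellipticity:\\
the $\Gamma$-closure of 3D nonlinear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all $\Gamma$-limits of nonlinearly elastic composites whose contrast is not bounded. For thin rods in the bending regime, bounded contrast always leads to a quadratic bending-torsion energy. We show that a reinforcement of vanishing volume fraction produces exactly those functionals which are lower semicontinuous, frame indifferent, zero on the straight rod, and not smaller than the energy of the unreinforced rod. If the matrix is allowed to become soft, the last condition disappears, for rods, plates and three-dimensional bodies alike. This is the nonlinear counterpart of the closure theorem of Camar-Eddine and Seppecher. It also holds for a single material with holes, with injective and orientation preserving deformations. Finally, we prove that the effective densities of periodic two-phase composites are dense among all nonnegative, frame indifferent, quasiconvex functions that vanish at the identity.
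\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the set of all models that can be derived from 3D nonlinear elasticity by homogenization, with or without a simultaneous reduction of dimension. We put no restriction on the geometry of the phases or on the ratio of their stiffnesses, and we characterize this set completely.

The variational derivation of one-dimensional models started with the string model of \cite{ABP91}. The rigidity estimate of \cite{FJM02} gave access to bending theories, and in \cite{MM03} it was used to derive the bending-torsion theory of homogeneous rods. Periodic rods were treated in \cite{Neu12}. In \cite{MV14} Marohni\'c and Vel\v{c}i\'c removed every assumption on the geometry of the microstructure. They showed that, along a subsequence, the limit is always of the form
\begin{equation}\label{kirchhoff}
\int_0^L Q_0(x_1,R^tR')\ud x_1,
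\end{equation}
where $R$ is the frame of an inextensible curve and $Q_0(x_1,\cdot)$ is a quadratic form. An analogous result for von K\'arm\'an plates is in \cite{Vel13}. The set of attainable limits, called the $\Gamma$-closure, was studied in \cite{BV17}, where it is shown to be local. All these works assume that the stiffness lies between two constants independent of the thickness.

Without such bounds the type of the model can change. Stiff fibres in a soft matrix give nonlocal terms \cite{BB98} and second gradient terms \cite{PS97}, and pantographic beams give energies of higher order \cite{ASI03}. For a class of nonlinear composites with high contrast see \cite{CC12}. In \emph{linearized} elasticity it is known how far this goes. Milton and Cherkaev \cite{MC95} showed that every positive definite elasticity tensor can be realized by mixing a sufficiently stiff and a sufficiently soft isotropic phase. Camar-Eddine and Seppecher \cite{CS03} proved that in three dimensions the Mosco closure of the isotropic elasticity functionals consists of all nonnegative, lower semicontinuous quadratic functionals that vanish on infinitesimal rigid motions. For large deformations, the closest result we know is that of Milton \cite{Mil13}, who characterized the macroscopic trajectories of periodic arrays of rigid bars and pivots with one degree of freedom. It concerns the kinematics of idealized structures. To our knowledge the closure problem for the energies of nonlinear elasticity has been open.

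Every $\Gamma$-limit of elastic energies is nonnegative, lower semicontinuous, invariant under rigid motions and zero on the reference configuration. We call such functionals \emph{admissible} and prove the following.
\begin{enumerate}[(1)]
\item Take a composite rod with the limit \eqref{kirchhoff} and stiffen it on a set of vanishing volume fraction. The limits obtained in this way are exactly the admissible functionals that are not smaller than \eqref{kirchhoff}. The same holds for plates and for three-dimensional bodies, with their own unreinforced limits (Theorem \ref{thmA}, Corollary \ref{corrod}).
\item Every admissible functional is a limit of composites of two multiples of one given material. The recovery sequences can be chosen continuously along paths of continuous energy, so the microstructure creates no energy barriers along such paths (Theorem \ref{thmB}).
\item The locally uniform limits of effective densities of periodic two-phase composites are exactly the frame indifferent quasiconvex functions $f\geq0$ with $f(I)=0$ (Theorem \ref{thmC}). This is the nonlinear counterpart of \cite{MC95}.
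\item After normalization of the energy, every admissible functional is also a limit of bodies made of one given material with holes. Here the material law may be infinite when $\det F\leq0$, and interpenetration may be forbidden (Theorem \ref{thmD}).
\end{enumerate}

Two ideas are taken from the linear theory \cite{BB98,CS03}: the reduction to interactions between finitely many nodes, and the use of thin stiff fibres to transmit them. In that theory a quadratic interaction is a sum of squares, which can be built one at a time. A general nonlinear interaction has no such structure, and we let a machine compute it. The idea of computing with mechanisms goes back to Kempe \cite{Kem76}; see \cite{KM02}, and \cite{Mil13} for its use in metamaterials. We need a machine which has no unwanted configurations, whose joints fit into an arbitrarily small ball in the stress-free state, and which is a limit of elastic bodies. We build it from rigid parts and slack cables in Section \ref{secmech}. In Section \ref{secmicro} we replace the cables by thin wires, which behave as the strings of \cite{ABP91}.

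The results have two limitations. We give no estimate of the contrast or of the complexity of the geometry. Also, in (1)--(3) the matrix is strongly distorted near the fibres, so we assume that its energy has quadratic growth. Statement (4) is free of this assumption, but we prove neither a periodic version of it nor the continuity along paths.

\subsection{Notation}

We write $\M^3$ for the $3\times3$ matrices, $I$ for the unit matrix, $\id$ for the identity map and $e_1,e_2,\dots$ for the canonical basis vectors. The group of rigid motions $x\mapsto Rx+b$, $R\in\SO$, is $\SE$, and compositions with its elements are written as products. A domain is a connected open set. The characteristic function and the Lebesgue measure of a set $S$ are $\chi_S$ and $|S|$. We put $\nabla_h=(\partial_1,\frac1h\partial_2,\frac1h\partial_3)$ and $Y=(0,1)^3$. Deformations take values in $\R^3$, which we omit from the notation of function spaces. Integral functionals are extended by $+\infty$ from $W^{1,2}$ to $L^2$. The parameter $h$ runs through a sequence decreasing to zero.

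\section{Derivation of the models}

\subsection{General framework}

Throughout the paper we fix one material from the class used in \cite{MV14}.

\begin{definition}[Material law]
$W:\M^3\to[0,+\infty]$ is a Borel function with the following properties, for some $\eta_1,\eta_2,\rho>0$.
\begin{enumerate}[(W1)]
\item $W(RF)=W(F)$ for all $R\in\SO$, $F\in\M^3$.
\item $W(F)\geq\eta_1\dist^2(F,\SO)$ for all $F$, and $W(F)\leq\eta_2\dist^2(F,\SO)$ if $\dist^2(F,\SO)\leq\rho$.
\item $W(I+G)=Q(G)+o(|G|^2)$ as $G\to0$, with a quadratic form $Q$.
\end{enumerate}
We say that $W$ has \emph{quadratic growth} if it is continuous and the upper bound in (W2) holds for all $F$.
\end{definition}

These properties imply $Q(G)=Q(\sym G)\geq\eta_1|\sym G|^2$. We will use the rigidity estimate of \cite{FJM02}, combined with Poincar\'e's inequality: for a bounded Lipschitz domain $O$ and $u\in W^{1,2}(O)$ there is $g\in\SE$ such that
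\begin{equation}\label{rigidity}
\|u-g\|_{W^{1,2}(O)}\leq C(O)\|\dist(\nabla u,\SO)\|_{L^2(O)}.
\end{equation}

The next definition lets us treat rods, plates and bodies together.

\begin{definition}[Configuration space]\label{defspace}
We are given bounded Lipschitz domains $U_h\subset\R^3$, a separable Hilbert space $X$ on which $\SE$ acts by isometries, a point $x^*\in X$, and linear isomorphisms $\Pi_h:L^2(U_h)\to X$ such that
\[
\Pi_h(gu)=g\,\Pi_hu\quad(g\in\SE),\qquad \Pi_h\id=x^*.
\]
A functional $\cF:X\to[0,+\infty]$ is \emph{admissible} if it is lower semicontinuous, invariant under $\SE$, and $\cF(x^*)=0$.
\end{definition}

For a three-dimensional body we take $U_h=U$, $X=L^2(U)$ and $\Pi_hu=u$. For a rod let $\omega\subset\R^2$ be a bounded Lipschitz domain with centroid at the origin, and put
\[
U_h=(0,L)\times h\omega,\qquad \Omega=(0,L)\times\omega,\qquad d_\omega=(0,x_2,x_3)^t.
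\]
Given $u$, let $y(x)=u(x_1,hx_2,hx_3)$ and let $\bar y(x_1)$ be the mean of $y$ over $\omega$. We set
\[
X=L^2(0,L)\times\Big\{b\in L^2(\Omega):\int_\omega b\ud x_2\ud x_3=0\Big\},\qquad
\Pi_hu=\Big(\bar y,\frac{y-\bar y}{h}\Big).
\]
Translations act on the first component, rotations on both, and $x^*=(x_1e_1,d_\omega)$. Thus a point of $X$ records the central line and the shape of each cross-section. Plates are treated in the same way.

We say that functionals $E^h$ on $L^2(U_h)$ $\Gamma$-converge to $\cF$ if $E^h\circ\Pi_h^{-1}$ do so in the norm topology of $X$. If the $E^h$ are nonnegative, frame indifferent and zero at $\id$, the limit is admissible. We will prove the lower bound in the following strong form.
\begin{itemize}
\item[(L)] If $\sup_hE^h(u_h)<\infty$, then there are $x_h\in X$ with $\|\Pi_hu_h-x_h\|\to0$ and $\cF(x_h)\leq E^h(u_h)+o(1)$.
\end{itemize}
For admissible $\cF$, property (L) implies the liminf inequality. It implies the liminf inequality for weak convergence too, if $\cF$ is weakly lower semicontinuous. Moreover, if the sublevel sets of $\cF$ are compact up to translations, then sequences with bounded energy are precompact up to translations.

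\begin{assumption}[Matrix]\label{assmatrix}
$E_0^h(u)=\int_{U_h}W_0^h(x,\nabla u)\ud x$, where $W_0^h$ is a frame indifferent Carath\'eodory function and
\[
C_h^{-1}\dist^2(F,\SO)\leq W_0^h(x,F)\leq C_h\dist^2(F,\SO)
\]
for some $C_h>0$. The functionals $E_0^h$ $\Gamma$-converge to a functional $\cF_0$.
\end{assumption}

\begin{remark}\label{remrod}
Let $(W^h)$ be an admissible composite material in the sense of \cite{MV14}, with quadratic growth. Put $W_0^h(x_1,hx_2,hx_3,F)=h^{-4}W^h(x,F)$, so that
\[
E_0^h(u)=h^{-2}\int_\Omega W^h(x,\nabla_hy)\ud x.
\]
By \cite[Section 2.4]{MV14}, the following holds along a subsequence. Sequences of bounded energy have subsequences with $\nabla_hy^h\to R$ in $L^2$, where $R\in W^{1,2}((0,L);\SO)$, and \eqref{kirchhoff} is the $\Gamma$-limit with respect to this convergence. By Poincar\'e's inequality, $\nabla_hy^h\to R$ implies that up to translations $\Pi_hu_h\to(\int_0^{x_1}Re_1,Rd_\omega)$. So the two notions of convergence agree on sequences of bounded energy, up to translations. Hence Assumption \ref{assmatrix} holds, with $\cF_0$ given by \eqref{kirchhoff} on the translates of such pairs and by $+\infty$ elsewhere.
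\end{remark}

\subsection{Characterization of cable mechanisms}\label{secmech}

This subsection is purely geometric. Fix an open ball $B\subset\R^3$ and a cube of parameters $Z=[-1,1]^d$. An \emph{axis} is an oriented line that meets $B$, and $t(\cA,\phi)\in\SE$ is the rotation about the axis $\cA$ by the angle $\phi$. A \emph{motion} is a continuous map $g:Z\to\SE$ with $g(0)=\id$. It describes a rigid part whose position depends on $z\in Z$. We also fix an axis $\cA_0$.

\begin{definition}[Tight mechanism]
A \emph{mechanism} is a finite list of motions $g_0,\dots,g_m$ which begins with $g_0=\id$ and $g_l(z)=t(\cA_0,z_l)$, $l=1,\dots,d$. We put
\[
\ell_{ij}(p,q)=\max_{z\in Z}|g_i(z)p-g_j(z)q|,\qquad p,q\in B.
\]
A \emph{placement} is a list of rigid motions $\bar g_0,\dots,\bar g_m$ with $\bar g_0=\id$. The mechanism is \emph{tight} if every placement satisfying
\begin{equation}\label{hull}
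|\bar g_ip-\bar g_jq|\leq\ell_{ij}(p,q)\qquad\text{for all } i,j \text{ and all } p,q\in B
\end{equation}
is equal to $(g_i(z))_i$ for some $z\in Z$. By $\cG$ we denote the set of motions that occur in tight mechanisms.
\end{definition}

The number $\ell_{ij}(p,q)$ is the length of the shortest cable which can join the point $p$ of part $i$ to the point $q$ of part $j$ without obstructing the prescribed motions. Tightness means that these cables together exclude all other positions.

The list $g_0,\dots,g_d$ is tight. Indeed, $\ell_{0l}(p,p)=0$ for $p\in\cA_0\cap B$, so \eqref{hull} gives $\bar g_l=t(\cA_0,\theta)$ for some $\theta$. Take a point $q$ on a circle around $\cA_0$ contained in $B$, and let $p=t(\cA_0,\theta+\pi)q$. Then $|p-\bar g_lq|$ is the diameter of the circle. By \eqref{hull} this distance is attained for some $z$, and so $\theta\in[-1,1]$ modulo $2\pi$.

Since $g_1,\dots,g_d$ determine $z$, two tight mechanisms can be joined along their common beginning to form a tight mechanism. Repeating a motion also preserves tightness. Hence any finite list of elements of $\cG$ is part of one tight mechanism.

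Let $\Psi$ be the set of continuous $\psi:\R\to\R$ with $\psi(0)=0$. The next lemma shows that cables can make the angle of one hinge an arbitrary function of the angle of another.

\begin{lemma}\label{lemhinge}
Let $\phi\in C(Z)$, $\phi(0)=0$, $|\phi|<\pi$. If $g$ and $g\,t(\cA,\phi)$ belong to $\cG$, then $g\,t(\cA',\psi\circ\phi)\in\cG$ for every axis $\cA'$ and every $\psi\in\Psi$.
\end{lemma}

\begin{proof}
We may assume that $\cA$ and $\cA'$ are different lines. Otherwise we apply this case twice, passing through a third axis.

Choose $o\in(\cA\cap B)\setminus\cA'$ and $o'\in(\cA'\cap B)\setminus\cA$. The vector $o-o'$ is parallel to neither axis. Let $e$ and $e'$ range over the unit circles orthogonal to $\cA$ and $\cA'$. As $r\to0$,
\[
\frac{1}{2r}\Big(|(o+re)-(o'+re')|^2-|o-o'|^2\Big)\to(o-o')\cdot(e-e')
\]
in $C^2$ of this torus. The limit has a unique maximum point, which is nondegenerate. So there are circles $C,C'\subset B$ around $\cA,\cA'$ such that $|x-x'|$ has exactly one maximum point $(x_*,x_*')$ in $C\times C'$.

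Take a tight mechanism containing $g_i=g$ and $g_j=g\,t(\cA,\phi)$, and append $g_k=g\,t(\cA',\psi\circ\phi)$. Let a placement satisfy \eqref{hull}. Its old entries are those of some $z\in Z$. Since $\ell_{ik}(p,p)=0$ on $\cA'\cap B$, we have $\bar g_k=g(z)t(\cA',\theta)$ for some $\theta$. Put
\[
p=t(\cA,-\phi(z))x_*\in C,\qquad q=t(\cA',-\theta)x_*'\in C'.
\]
Then $|\bar g_jp-\bar g_kq|=|x_*-x_*'|$. By \eqref{hull} there is $z'\in Z$ with
\[
|t(\cA,\phi(z'))p-t(\cA',\psi(\phi(z')))q|\geq|x_*-x_*'|.
\]
The uniqueness of the maximum point gives $\phi(z')=\phi(z)$ and $\psi(\phi(z'))=\theta$ modulo $2\pi$. As $|\phi|<\pi$, the first equality holds in $\R$. Hence $\bar g_k=g_k(z)$.
\end{proof}

\begin{proposition}\label{proptrans}
Suppose that each component of $w:Z\to\R^3$ has the form $\psi\circ P$, where $\psi\in\Psi$ and $P$ is a polynomial with $P(0)=0$. Then the translation by $w(z)$ belongs to $\cG$.
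\end{proposition}

\begin{proof}
For $g\in\cG$ let $\cV(g)$ be the set of $\phi\in C(Z)$ with $\phi(0)=0$ such that $g\,t(\cA,\psi\circ\phi)\in\cG$ for all axes $\cA$ and all $\psi\in\Psi$. It is closed under composition with elements of $\Psi$, in particular under scalar multiples and squares.

\emph{Step 1: $\cV(g)$ is an algebra.} Let $\phi_1,\phi_2\in\cV(g)$. After scaling we may assume $|\phi_1|,|\phi_2|<1$. The motions $g'=g\,t(\cA_0,\phi_1)$ and $g\,t(\cA_0,\phi_2)=g't(\cA_0,\phi_2-\phi_1)$ are in $\cG$. By Lemma \ref{lemhinge},
\[
g\,t\big(\cA_0,\tfrac12(\phi_1+\phi_2)\big)=g'\,t\big(\cA_0,\tfrac12(\phi_2-\phi_1)\big)\in\cG.
\]
The same lemma now gives $\phi_1+\phi_2\in\cV(g)$. Products follow by polarization.

\emph{Step 2: passing from one part to the next.} Call $g\in\cG$ \emph{complete} if $\cV(g)$ contains $z_1,\dots,z_d$. It then contains all functions $\psi\circ P$ as in the statement. By Lemma \ref{lemhinge}, the motion $\id$ is complete. Let $g$ be complete, let $\phi\in\cV(g)$ with $|\phi|<2$, and put $g'=g\,t(\cA,\phi)\in\cG$. Both
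\[
g't(\cA,-\phi)=g\qquad\text{and}\qquad g't(\cA,z_l-\phi)=g\,t(\cA,z_l)
\]
are in $\cG$, and $|z_l-\phi|<\pi$. Hence $-\phi$ and $z_l-\phi$ lie in $\cV(g')$, and so does $z_l$. Thus $g'$ is complete. By induction, $\cG$ contains every finite product of rotations whose angles have the form $\psi\circ P$ and are smaller than $2$ in absolute value.

\emph{Step 3: translations.} Let $\cA$ pass through the centre of $B$ with unit direction $\nu$. Let $v\perp\nu$ be nonzero and so short that $\cA\pm v$ are axes. If $R_\phi\in\SO$ is the rotation about $\nu$ by $\phi$, then $t(\cA+v,\phi)\,t(\cA,-\phi)$ is the translation by $(I-R_\phi)v$. Therefore
\[
t(\cA+v,\phi)\,t(\cA,-\phi)\,t(\cA-v,-\phi)\,t(\cA,\phi)
\]
is the translation by $(R_{-\phi}-R_\phi)v=2\sin\phi\;(v\wedge\nu)$. Choose $v\wedge\nu=|v|e_1$ and $\phi=\arcsin\big(w_1/(2k|v|)\big)$ with a large integer $k$. The $k$-th power of this product is the translation by $w_1e_1$. The other two components are obtained in the same way.
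\end{proof}

Finally we pass to finitely many cables, all of them slack. Let $U\supset B$ be a bounded domain and put $|g-g'|_U=\sup_{x\in U}|gx-g'x|$.

\begin{lemma}\label{lemfinite}
Let $g_0,\dots,g_m$ be tight and $\sigma>0$. There are $\lambda>0$ and finitely many \emph{cables} $(i,j,p,q,\ell)$, with $i\neq j$, $p,q\in B$ and $\ell>\ell_{ij}(p,q)$, having the following property. If a placement satisfies
\begin{equation}\label{margin}
|\bar g_ip-\bar g_jq|\leq\ell+\lambda\qquad\text{for each of these cables},
\end{equation}
then $\max_i|\bar g_i-g_i(z)|_U<\sigma$ for some $z\in Z$. We can arrange that every part $j\geq1$ is joined to part $0$ by a cable, and that all endpoints are distinct and avoid a given segment.
\end{lemma}

\begin{proof}
Begin with one cable from part $0$ to each other part. The placements that satisfy \eqref{margin} for these cables with $\lambda=1$, but violate the conclusion, form a compact set. By tightness, for each placement in this set there are a cable and $\lambda\in(0,1)$ with
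\[
\ell_{ij}(p,q)<\ell<\ell+\lambda<|\bar g_ip-\bar g_jq|.
\]
This is an open condition on the placement. We choose a finite subcover and take the least $\lambda$. After halving $\lambda$, the endpoints may be moved slightly.
\end{proof}

\subsection{Definition of the microstructure}\label{secmicro}

We now turn a mechanism into an elastic body. The data are:
\begin{itemize}
\item a bounded domain $U$ and disjoint closed balls $D_1,\dots,D_N\subset U$ with centres $x_a$, where radius zero is allowed;
\item linear maps $w_a:\R^d\to\R^3$, which prescribe the displacements of the balls;
\item a continuous $c:Z\to[0,\infty)$ with $c(0)=0$, which prescribes the energy;
\item a tolerance $\delta\in(0,1)$.
\end{itemize}
It is enough to prove Lemmas \ref{lemlower} and \ref{lemupper} below when $c=\max(P,0)$ for a polynomial $P$ with $P(0)=0$. The general case follows by replacing $\delta$ with $\delta/2$ and $c$ with such a function at distance at most $\delta/2$.

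\medskip\noindent\emph{The spring.} Choose a ball $B$ whose closure lies in $U\setminus\bigcup D_a$, and a segment in $B$ from $p_*$ to $q_*=p_*+\ell_*e_1$. Let
\[
Q_*=\min\{Q(G):G_{11}=1\}>0.
\]
Since $Q$ vanishes on skew matrices, there is a minimizer $G_*$ with $G_*e_1=e_1$. For small $\eps>0$ we define $\Delta:Z\to[0,\infty)$ and $\varrho_*>0$ by
\[
\Delta(z)=\eps\sqrt{c(z)},\qquad \pi\varrho_*^2\ell_*=\frac{\ell_*^2}{Q_*\eps^2}.
\]
We take $\zeta_*\in C_c^\infty(0,\ell_*)$ with $\int\zeta_*=1$ and $0\leq\zeta_*\leq(1+\eps)/\ell_*$. We claim that for small $\eps$, all $z$ and $s$, all $|H|\leq\eps^2$ and all $F\in\M^3$,
\begin{align}
\pi\varrho_*^2\ell_*\,W\big(I+\Delta(z)\zeta_*(s)G_*+H\big)&\leq c(z)+\tfrac\delta2,\label{springup}\\
\pi\varrho_*^2\ell_*\,W(F)&\geq c(z)+\frac{2\sqrt{c(z)}}{\eps}\big(\ell_*|Fe_1|-\ell_*-\Delta(z)\big)-\tfrac\delta2.\label{springlow}
\end{align}
By (W3), the left side of \eqref{springup} is at most $(1+\eps)^2c(z)+o(1)$ as $\eps\to0$. For \eqref{springlow} put $\mu=2Q_*\Delta(z)/\ell_*=O(\eps)$. It suffices to show that, uniformly in $F$ and $z$,
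\[
W(F)\geq\mu(|Fe_1|-1)-\frac{\mu^2}{4Q_*}-o(\eps^2).
\]
If $\dist(F,\SO)\geq\mu/\eta_1$, this follows from (W2) and $|Fe_1|-1\leq\dist(F,\SO)$. Otherwise $F=R(I+G)$ with $R\in\SO$ and $G=O(\eps)$. Then $W(F)\geq Q_*G_{11}^2-o(\eps^2)$ and $|Fe_1|-1=G_{11}+O(\eps^2)$, and Young's inequality applies. From now on $\eps$ is fixed.

\medskip\noindent\emph{The cables.} By Proposition \ref{proptrans} there is a tight mechanism, with distinct nonzero indices $i_1,\dots,i_N,i_*$, in which $g_{i_a}(z)$ is the translation by $w_a(z)$ and $g_{i_*}(z)$ is the translation by $\Delta(z)e_1$. Choose $\sigma\in(0,\delta)$ such that
\begin{equation}\label{sigma}
4\sigma\max\sqrt c\leq\eps\delta/2.
\end{equation}Take $\lambda$ and the cables from Lemma \ref{lemfinite}, with endpoints off the segment $[p_*,q_*]$. Then choose $\varrho>0$ so large that
\begin{equation}\label{varrho}
\Big(\frac{\ell}{\pi\eta_1\varrho^2\delta}\Big)^{1/2}\leq\frac\lambda2\qquad\text{for every cable length }\ell.
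\end{equation}

\medskip\noindent\emph{The skeleton.} Every cable satisfies $|p-q|<\ell$, because $g_i(0)=g_j(0)=\id$. We represent it by a smooth embedded arc $\gamma:[0,\ell]\to B$ from $p$ to $q$, parametrized by arc length. These arcs can be chosen disjoint from each other and from $[p_*,q_*]$: first take disjoint, almost straight arcs, and then lengthen each by a coil in a small ball that meets no other arc. We call these arcs and the segment $[p_*,q_*]$ the \emph{wires}. The segment is the \emph{spring}; its end $p_*$ belongs to part $0$ and its end $q_*$ to part $i_*$.

For each $i$ we choose a connected finite union of closed segments $T_i\subset U$ which contains all wire ends belonging to part $i$, and also $x_a$ if $i=i_a$. Put $K_{i_a}=T_{i_a}\cup D_a$, and $K_i=T_i$ for the other indices. Finitely many smooth arcs and disjoint closed balls do not disconnect a domain in $\R^3$. So we can arrange that the $K_i$ are pairwise disjoint and that the wires meet them only at their ends. Let $\Sigma$ be the union of the $K_i$ and the wires. It is compact and connected.

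\medskip\noindent\emph{The elastic body.} Let $O_i\supset K_i$ be Lipschitz domains with closures in $U$; they will be chosen later. For small $r>0$ we surround each cable arc by the tube of normal discs of radius $\varrho r$, and the spring by the tube of radius $\varrho_*r$. We denote the union of these open tubes by $\mathcal T_r$ and define
\[
S_r=\mathcal T_r\cup\bigcup_iO_i,\qquad E_r(u)=\frac1{r^2}\int_{S_r}W(\nabla u)\ud x.
\]

\begin{lemma}\label{lemlower}
For every choice of the $O_i$ there is $C>0$ such that the following holds for small $r$. Let $u\in W^{1,2}(S_r)$ and $E_r(u)\leq1/\delta$. Then, after composing $u$ with a rigid motion, there are $z\in Z$ and $\bar g_i\in\SE$ with
\[
|\bar g_i-g_i(z)|_U\leq\delta,\qquad \|u-\bar g_i\|_{L^2(O_i)}+\|u\|_{L^2(\mathcal T_r)}\leq Cr,\qquad c(z)\leq E_r(u)+\delta.
\]
\end{lemma}

\begin{proof}
All constants and all terms $o(1)$, as $r\to0$, are uniform in $u$. By \eqref{rigidity} there are $\bar g_i\in\SE$ with $\|u-\bar g_i\|_{W^{1,2}(O_i)}\leq Cr$. We may assume that $\bar g_0=\id$.

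Consider a cable $(i,j,p,q,\ell)$ with arc $\gamma$ and tube $T$. Let $\bar u(s)$ be the mean of $u$ over the normal disc at $\gamma(s)$. We parametrize $T$ as $\gamma(s)+\xi$, where $\xi$ has fixed coordinates in a parallel normal frame. Then $\partial_s(\gamma+\xi)=(1-\xi\cdot\gamma'')\gamma'$, the Jacobian is $1-\xi\cdot\gamma''$, and $|T|=\pi\varrho^2r^2\ell$. Since $|\nabla u\,\gamma'|\leq1+\dist(\nabla u,\SO)$, we obtain $\|\bar u'\|_{L^2}\leq C$ and, by \eqref{varrho},
\begin{equation}\label{length}
\int_0^\ell|\bar u'|\ud s\leq\frac{1}{\pi\varrho^2r^2}\int_T|\nabla u\,\gamma'|\ud x\leq\ell+\frac\lambda2.
\end{equation}
An initial piece $T'$ of the tube, of fixed length $s_0>0$, lies in $O_i$. By the inequalities of H\"older and Sobolev,
\[
\|u-\bar g_i\|_{L^2(T')}\leq|T'|^{1/3}\|u-\bar g_i\|_{L^6(O_i)}\leq Cr^{5/3}.
\]
Hence $\|\bar u-\bar g_i\gamma\|_{L^2(0,s_0)}\leq Cr^{2/3}$. The derivative of this difference is bounded in $L^2$, so $\bar u(0)=\bar g_ip+o(1)$. In the same way $\bar u(\ell)=\bar g_jq+o(1)$. Now \eqref{length} implies \eqref{margin} for small $r$. Lemma \ref{lemfinite} gives $z\in Z$ with $|\bar g_i-g_i(z)|_U<\sigma$ for all $i$.

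The bound on $\|\bar u'\|_{L^2}$ and the identification of the end values hold also for the spring. Thus $\bar u$ is bounded on every wire, and Poincar\'e's inequality on the discs gives $\|u\|_{L^2(\mathcal T_r)}\leq Cr$. On the tube $T_*$ of the spring we have, for small $r$,
\[
\frac{\ell_*}{|T_*|}\int_{T_*}|\partial_1u|\ud x\geq|\bar g_{i_*}q_*-p_*|-o(1)\geq\ell_*+\Delta(z)-2\sigma.
\]
We average \eqref{springlow} with $F=\nabla u$ over $T_*$ and use \eqref{sigma}. This yields $E_r(u)\geq c(z)-\delta$.
\end{proof}

\begin{lemma}\label{lemupper}
\begin{enumerate}[(a)]
\item There are a neighbourhood $\mathcal N$ of $\Sigma$ with closure in $U$, neighbourhoods $\mathcal N_i\subset\mathcal N$ of the $K_i$, and a continuous map $Z\ni z\mapsto V_z\in C^2(\overline{\mathcal N})$ with $V_z=g_i(z)$ on $\mathcal N_i$, such that the following holds. If $O_i\subset\mathcal N_i$ for all $i$ and $r$ is small, then $E_r(V_z)\leq c(z)+\delta$ for all $z\in Z$.
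\item Suppose that the $D_a$ are points, and fix $z\in Z$. There is a smooth, orientation preserving embedding $V$ of a neighbourhood of $\Sigma$ with the following properties. On a neighbourhood $\mathcal N_i$ of each $K_i$ it is a rigid motion $\bar g_i$, with $|\bar g_i-g_i(z)|_U\leq\delta$. If $O_i\subset\mathcal N_i$ for all $i$ and $r$ is small, then $E_r(V)\leq c(z)+\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\vartheta>0$ be so small that $2\vartheta\leq\eps^2$, $9\vartheta^2\leq\rho$ and $9\vartheta^2\eta_2\pi\varrho^2\sum\ell\leq\delta/2$, where the sum is over all cables.

(a) For a cable $(i,j,p,q,\ell)$ with arc $\gamma$ we have $|g_j(z)q-g_i(z)p|<\ell$ on $Z$. Lemma \ref{lemwire} gives smooth matrix fields $A_z(s)$, continuous in $z$, which are equal to $\nabla g_i(z)$ near $s=0$ and to $\nabla g_j(z)$ near $s=\ell$, and satisfy
\[
\dist(A_z,\SO)\leq\vartheta,\qquad \int_0^\ell A_z\gamma'\ud s=g_j(z)q-g_i(z)p.
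\]
For the spring we take $A_z=I+\Delta(z)\zeta_*G_*$. It satisfies the corresponding end conditions and integral identity. In a tubular neighbourhood of each wire we define
\[
V_z(\gamma(s)+\xi)=g_i(z)p+\int_0^sA_z\gamma'+A_z(s)\xi,\qquad \xi\perp\gamma'(s).
\]
Near the ends this agrees with $g_i(z)$ and $g_j(z)$ respectively. Setting $V_z=g_i(z)$ near $K_i$, we therefore get smooth maps on a neighbourhood of $\Sigma$ that does not depend on $z$.

On the wires $\nabla V_z(\gamma(s))=A_z(s)$. For small $r$ it follows that $|\nabla V_z-A_z(s)|\leq\vartheta$ in the tubes. The sets $O_i$ carry no energy. The cables contribute at most $\delta/2$ to $E_r$ by (W2), and the spring at most $c(z)+\delta/2$ by \eqref{springup}. These bounds remain true if $\nabla V_z$ is changed on the wires by at most $\vartheta$.

(b) Let $K_i^+$ be the union of $K_i$ and short closed end pieces of the wires attached to it, chosen so that $V_z=g_i(z)$ near $K_i^+$. Each $K_i^+$ is a finite union of smooth arcs. Hence the sets $g_i(z)K_i^++b_i$ are pairwise disjoint for almost all vectors $b_i\in\R^3$, and we choose these vectors small.

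On each wire take a smooth function $b(s)$, small in $C^1$, which is equal to the respective vectors $b_i$ on the two end pieces. On $K_i$ put $b=b_i$. The curves $V_z\circ\gamma+b$ are immersed. By general position of curves in $\R^3$, a further $C^1$-small change of $b$ outside the end pieces makes $V_z+b$ injective on $\Sigma$.

We extend $b$ by $b_i$ near $K_i$ and as a constant on each normal disc, and put $V=V_z+b$. We may assume that $|b_i|\leq\delta$ and that $|\nabla V-\nabla V_z|\leq\vartheta$ on $\Sigma$. Then the energy bound holds, and $\det\nabla V>0$ on $\Sigma$ because $\eps$ is small. A local diffeomorphism which is injective on a compact set is injective on a neighbourhood of that set.
\end{proof}

Next we place this body in a matrix. The following proposition is the tool for the first three theorems.

\begin{proposition}\label{propmain}
Let $U$ be a bounded Lipschitz domain, let $\varphi_1,\dots,\varphi_d:U\to\R^3$ be Lipschitz, and put
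\[
u_z=\id+\sum_{l=1}^dz_l\varphi_l,\qquad z\in Z.
\]
Let $c:Z\to[0,\infty)$ be continuous with $c(0)=0$, and let $\delta>0$. Then there are $\beta>0$ and an open set $S$, with $\overline S\subset U$ and $|S|\leq\delta$, such that $E_S(u)=\beta\int_SW(\nabla u)\ud x$ has the following properties.
\begin{enumerate}[(a)]
\item There is a continuous map $Z\ni z\mapsto v_z\in W^{1,2}(U)$ such that $v_z=u_z$ near $\partial U$ and
\[
\|v_z-u_z\|_{W^{1,2}(U)}\leq\delta,\qquad E_S(v_z)\leq c(z)+\delta.
\]
\item If $u\in W^{1,2}(U)$ and $E_S(u)+\|\nabla u\|_{L^2(U)}^2\leq1/\delta$, then there are $z\in Z$ and $g\in\SE$ such that
\[
\|u-gu_z\|_{L^2(U)}\leq\delta,\qquad c(z)\leq E_S(u)+\delta.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the nodes.} Let $\Lambda\geq1$ bound the Lipschitz constants of all $u_z$. For $\theta\in(0,\frac18)$ and $\tau\in(0,1)$ consider the cubes of a grid of mesh $\tau$ that are contained in $U$. Let $x_a$ be their centres, let $D_a$ be the closed ball of radius $\theta\tau$ around $x_a$, and put $w_a(z)=u_z(x_a)-x_a$. Take cut-off functions $\zeta_a$ which equal $1$ near $D_a$, are supported in the doubled ball, and satisfy $|\nabla\zeta_a|\leq C/(\theta\tau)$. Define
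\[
\tilde u_z=u_z+\sum_a\zeta_a\big(\id+w_a(z)-u_z\big).
\]
The difference $\tilde u_z-u_z$ and its gradient are bounded by $C\Lambda$ and vanish outside a set of measure $C\theta^3|U|$. We fix $\theta$ such that, for all $\tau$ and $z$,
\[
\|\tilde u_z-u_z\|_{W^{1,2}}\leq\delta/2,\qquad \sum_a|D_a|\leq\delta/2.
\]
For small $\tau$ and all $v\in W^{1,2}(U)$ we have
\begin{equation}\label{poincare}
\|v\|_{L^2(U)}^2\leq C_1\sum_a\|v\|_{L^2(D_a)}^2+C_1\tau\|\nabla v\|_{L^2(U)}^2,\qquad C_1=C_1(U,\theta).
\end{equation}
On each cube this is Poincar\'e's inequality. The rest of $U$ lies within distance $2\tau$ of the Lipschitz boundary. The integral of $|v|^2$ over it is at most $C\tau\|v\|_{W^{1,2}(U)}^2$, and the term $C\tau\|v\|_{L^2(U)}^2$ can be absorbed.

We now perform the construction of this subsection with the data $D_a,w_a,c$ and a tolerance $\delta'\leq\delta$. We will take $S=S_r$ and $\beta=r^{-2}$.

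\emph{Step 2: proof of (b).} Let $u$ be as in (b). Normalize it by a rigid motion and choose $z$ as in Lemma \ref{lemlower}. Then $c(z)\leq E_S(u)+\delta$. On $D_a$ we have $|\bar g_{i_a}-u_z|\leq\delta'+\Lambda\tau$. So \eqref{poincare} gives
\[
\|u-u_z\|_{L^2(U)}^2\leq2C_1|U|(\delta'+\Lambda\tau)^2+2C_1\tau\big(\delta^{-1}+3\Lambda^2|U|\big)+Cr^2.
\]
We fix $\tau$ and $\delta'$ so that the first two terms add up to at most $\delta^2/2$. Then (b) holds for every choice of the $O_i$, provided $r$ is small.

\emph{Step 3: proof of (a).} The union of the $T_i$ and the wires consists of finitely many smooth arcs, so it has zero $W^{1,2}$-capacity in $\R^3$. Hence there is $\zeta\in C_c^\infty(\mathcal N)$ which equals $1$ near this union and has arbitrarily small $W^{1,2}$ norm. With $V_z$ from Lemma \ref{lemupper}(a) we put
\[
v_z=\tilde u_z+\zeta(V_z-\tilde u_z).
\]
The maps $V_z-\tilde u_z$ are bounded in $W^{1,\infty}(\mathcal N)$. We can therefore choose $\zeta$ such that $\|v_z-\tilde u_z\|_{W^{1,2}}\leq\delta/2$ for all $z$. Since $\tilde u_z=V_z$ near each $D_a$, we have $v_z=V_z$ on a neighbourhood of $\Sigma$ that does not depend on $z$.

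Only now we choose the sets $O_i\subset\mathcal N_i$. We take them inside this neighbourhood and with total volume less than $\delta$. For small $r$ we get $|S_r|\leq\delta$ and $E_S(v_z)=E_r(V_z)\leq c(z)+\delta$.
\end{proof}

\subsection{Identification of the $\Gamma$-closure}

We begin with the case in which the matrix is given and can only be reinforced.

\begin{theorem}\label{thmA}
Let Assumption \ref{assmatrix} hold and let $\cF:X\to[0,+\infty]$. The following are equivalent.
\begin{enumerate}[(i)]
\item There are numbers $\beta_h>0$ and open sets $S_h\subset U_h$ such that
\[
E^h(u)=E_0^h(u)+\beta_h\int_{S_h}W(\nabla u)\ud x
\]
$\Gamma$-converges to $\cF$.
\item $\cF$ is admissible and $\cF\geq\cF_0$.
\end{enumerate}
In this case one can also achieve $|S_h|/|U_h|\to0$ and property (L).
\end{theorem}

\begin{proof}
Clearly (i) implies (ii). Assume (ii). Choose $x^0=x^*,x^1,x^2,\dots$ such that the pairs $(x^j,\cF(x^j))$ are dense in the graph of $\cF$ over $\{\cF<\infty\}$.

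Fix $n\in\N$. By the $\Gamma$-convergence of $E_0^h$ there are $\rho_n\in(0,1/n)$ and $h_n>0$ such that the following holds for $h\leq h_n$ and $j\leq n$. First,
\begin{equation}\label{matrixlow}
E_0^h(u)\geq\cF_0(x^j)-\tfrac1n\qquad\text{whenever }\|\Pi_hu-x^j\|\leq3\rho_n.
\end{equation}
Second, there are maps $u_h^j$ with
\[
\|\Pi_hu_h^j-x^j\|\leq\rho_n/n^2,\qquad E_0^h(u_h^j)\leq\cF_0(x^j)+\tfrac1n.
\]
They can be taken Lipschitz, since $E_0^h$ is continuous on $W^{1,2}$. We let $n=n(h)$ tend to infinity so slowly that $h\leq h_{n(h)}$ for small $h$. For $z\in[-1,1]^n$ define
\begin{align*}
u_z&=\id+\sum_{j=1}^nz_j(u_h^j-\id),\\
c(z)&=\min_{0\leq j\leq n}\Big\{\cF(x^j)-\cF_0(x^j)+\frac{n}{\rho_n}\dist\big(\Pi_hu_z,\SE x^j\big)\Big\}.
\end{align*}
The function $c$ is continuous and nonnegative, and $c(0)=0$. We apply Proposition \ref{propmain} on $U_h$ to obtain $S_h$ and $\beta_h$. We take $\delta=\delta(h)\leq\min(1/n,h|U_h|)$, and so small that the two estimates below hold.

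For $1\leq j\leq n$ we have $c(e_j)\leq\cF(x^j)-\cF_0(x^j)+1/n$. By part (a) and the continuity of $E_0^h$ and $\Pi_h$,
\[
\|\Pi_hv_{e_j}-x^j\|\leq\tfrac2n,\qquad E^h(v_{e_j})\leq\cF(x^j)+\tfrac4n.
\]
This gives recovery sequences for $x^1,x^2,\dots$, and $\id$ is one for $x^0$. A diagonal argument gives them for all $x$ with $\cF(x)<\infty$.

Now let $E^h(u)\leq n-1$. Then $\|\nabla u\|_{L^2}$ is bounded by a constant that does not depend on $\delta$. So part (b) applies and gives $z$ and $g$ with
\[
\|\Pi_hu-g\Pi_hu_z\|\leq\rho_n,\qquad c(z)\leq\beta_h\int_{S_h}W(\nabla u)\ud x+\tfrac1n\leq n.
\]
Let $j$ attain the minimum in $c(z)$. Then $\dist(\Pi_hu_z,\SE x^j)\leq\rho_n$, and therefore $\|\Pi_hu-g'x^j\|\leq3\rho_n$ for some $g'\in\SE$. By \eqref{matrixlow} and frame indifference,
\[
E^h(u)\geq\cF_0(x^j)+c(z)-\tfrac2n\geq\cF(g'x^j)-\tfrac2n.
\]
This proves (L), and with it the liminf inequality.
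\end{proof}

\begin{corollary}\label{corrod}
Let $(W^h)$ be a composite rod as in Remark \ref{remrod}, with limit density $Q_0$, and let $\mathcal I:W^{1,2}((0,L);\SO)\to[0,+\infty]$. There are $\beta_h>0$ and open sets $S_h\subset\Omega$ with $|S_h|\to0$ such that
\[
\frac1{h^2}\int_\Omega\Big(W^h(x,\nabla_hy)+\beta_h\chi_{S_h}W(\nabla_hy)\Big)\ud x
\]
$\Gamma$-converges to $\mathcal I$, with respect to the convergence $\nabla_hy^h\to R$ in $L^2$, if and only if $\mathcal I$ is sequentially weakly lower semicontinuous and
\[
\mathcal I(I)=0,\qquad \mathcal I(\bar RR)=\mathcal I(R)\geq\int_0^LQ_0(x_1,R^tR')\ud x_1
\]
for all $R$ and all constant rotations $\bar R$.
\end{corollary}

\begin{proof}
The functional \eqref{kirchhoff} is coercive in $W^{1,2}$ \cite{MV14}. So for functionals above it, sequential weak lower semicontinuity is equivalent to lower semicontinuity in $X$. The claim follows from Theorem \ref{thmA} and Remark \ref{remrod}.
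\end{proof}

\begin{remark}
In Corollary \ref{corrod} the energy scaling, the coercivity constant and the limit configurations are those of \cite{MV14}. Only the uniformity in $h$ of the upper bounds on the material law is given up. One can then add to \eqref{kirchhoff}, for example, the integral of any convex function of $R^tR'$ which is nonnegative and zero at zero, the term $\int|(R^tR')'|^2$, the nonlocal term $\iint|R(s)-R(s')|^2$, or the constraint $|R'|\leq1$.
\end{remark}

Next we allow the matrix to become soft.

\begin{theorem}\label{thmB}
Let $W$ have quadratic growth and let $U_h,X,\Pi_h$ be as in Definition \ref{defspace}. A functional $\cF$ is the $\Gamma$-limit of
\[
E^h(u)=\int_{U_h}(\alpha_h+\beta_h\chi_{S_h})W(\nabla u)\ud x,
\]
for some $\alpha_h,\beta_h>0$ and open sets $S_h\subset U_h$, if and only if it is admissible. In this case the composites can be chosen so that (L) and the following property hold.
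\begin{itemize}
\item[(R)] Let $k\geq0$ and let $x:[0,1]^k\to X$ be continuous, with $\cF\circ x$ finite and continuous. Then there are continuous maps $u_h:[0,1]^k\to W^{1,2}(U_h)$ such that $\Pi_hu_h\to x$ and $E^h(u_h)\to\cF\circ x$ uniformly on $[0,1]^k$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\cF$ be admissible. The case $k=0$ of (R) gives the recovery sequences, so it suffices to prove (L) and (R). The functionals
\begin{equation}\label{yosida}
\cF_n(x)=\inf_{x'\in X}\big\{\cF(x')+n\|x-x'\|\big\}
\end{equation}
are $n$-Lipschitz and invariant, and $0\leq\cF_n\leq\cF$.

For each $k$ the maps $(x,\cF\circ x)$ occurring in (R) form a subset of the separable space $C([0,1]^k;X\times\R)$. We choose a countable dense subset for each $k$ and enumerate all the chosen maps as $x^1,x^2,\dots$. Let $\mathcal K_n\subset X$ be the union of the ranges of $x^1,\dots,x^n$. It is compact.

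Given $h$, let $n=\lceil1/h\rceil$. Lipschitz maps are dense in $L^2(U_h)$. Hence there are linearly independent Lipschitz maps $\varphi_1,\dots,\varphi_d$ such that the orthogonal projection onto $x^*+\operatorname{span}(\Pi_h\varphi_l)$ moves the points of $\mathcal K_n$ by at most $n^{-2}$. After multiplying the $\varphi_l$ by a large constant, the projection of each $x\in\mathcal K_n$ is $\Pi_hu_{z(x)}$, where $z(x)\in Z$ is continuous in $x$. We put $c(z)=\cF_n(\Pi_hu_z)$ and choose $\alpha_h>0$ such that
\[
\alpha_h\int_{U_h}W(\nabla v)\ud x\leq\tfrac1n\qquad\text{whenever }\|v-u_z\|_{W^{1,2}}\leq1\text{ for some }z\in Z.
\]
After that we apply Proposition \ref{propmain} with a sufficiently small $\delta\leq1/n$.

By part (a), for $x\in\mathcal K_n$,
\[
\|\Pi_hv_{z(x)}-x\|\leq\tfrac2n,\qquad E^h(v_{z(x)})\leq\cF(x)+\tfrac3n.
\]
Let $x$ be as in (R). A diagonal argument gives continuous maps $u_h$ such that $\Pi_hu_h\to x$ and $E^h(u_h)\leq\cF\circ x+o(1)$ uniformly.

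If $E^h(u)\leq n$, part (b) gives $z$ and $g$ with $\|\Pi_hu-g\Pi_hu_z\|\leq1/n$ and $\cF_n(g\Pi_hu_z)\leq E^h(u)+1/n$. By \eqref{yosida} there is $x'\in X$ with
\[
\cF(x')+n\|x'-g\Pi_hu_z\|\leq E^h(u)+\tfrac2n.
\]
This proves (L). Finally we apply the liminf inequality to $u_h(t_h)$, for convergent sequences $t_h\in[0,1]^k$. Since $\cF\circ x$ is continuous, it follows that $E^h(u_h)\geq\cF\circ x-o(1)$ uniformly.
\end{proof}

We turn to classical periodic homogenization. Let $W$ have quadratic growth, let $\alpha,\beta>0$, and let $S\subset\R^3$ be open and $\Z^3$-periodic. By \cite{Bra85,Mul87} the effective behaviour of this composite is described by the quasiconvex density
\begin{equation}\label{whom}
W_{\hom}(F)=\inf_{k\in\N}\ \inf_{\varphi\in W^{1,2}_{\rm per}(kY)}\frac1{k^3}\int_{kY}(\alpha+\beta\chi_S)W(F+\nabla\varphi)\ud x.
\end{equation}

\begin{theorem}\label{thmC}
Let $W$ have quadratic growth. A function $f:\M^3\to\R$ is a locally uniform limit of densities of the form \eqref{whom} if and only if it is quasiconvex, frame indifferent, nonnegative, and $f(I)=0$.
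\end{theorem}

\begin{proof}
The four properties hold for \eqref{whom} and pass to locally uniform limits. Conversely, let $f$ have them; in particular $f$ is continuous. Fix $n\in\N$ and identify $Z=[-1,1]^9$ with a set of matrices. Put
\[
F_z=I+nz,\qquad u_z(x)=F_zx,\qquad c(z)=f(F_z).
\]
Fix $\alpha>0$. We apply Proposition \ref{propmain} on $Y$ with $\delta<1$, extend $S$ periodically, and denote the density \eqref{whom} by $W^\delta_{\hom}$. Taking $\varphi=v_z-u_z$ we get
\[
W^\delta_{\hom}(F_z)\leq f(F_z)+\delta+C(n)\alpha.
\]
We will prove that
\begin{equation}\label{perlow}
\liminf_{\delta\to0}\ \inf_{z\in Z}\big(W^\delta_{\hom}(F_z)-f(F_z)\big)\geq0.
\end{equation}
Choosing first $\alpha$ and then $\delta$, we then obtain $|W^\delta_{\hom}-f|\leq1/n$ on $I+nZ$, which proves the theorem.

In the rest of the proof the constants may depend on $n$, $\alpha$ and $f$, but not on $\delta$ or $k$. Consider a sequence $\delta\to0$, matrices $F^\delta\to F$ in $I+nZ$, and maps $u=F^\delta x+\varphi$, with $\varphi$ of period $k=k(\delta)$, which attain $W^\delta_{\hom}(F^\delta)$ up to $\delta$. For $m\in\Z^3$ let $E_m$ be the energy of $u$ in the cell $Y_m=m+Y$. Let $\langle\cdot\rangle$ denote the mean over the $k^3$ cells of one period. Then
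\[
\langle E_m\rangle\leq C,\qquad \|\nabla u\|_{L^2(Y_m)}^2\leq C(1+E_m).
\]

Call a cell good if $E_m\leq\delta^{-1/2}$. The fraction of bad cells is at most $C\delta^{1/2}$. For small $\delta$, Proposition \ref{propmain}(b) applies in each good cell. By the frame indifference of $f$ it gives an affine map $A_m$ with
\[
\|u-A_m\|_{L^2(Y_m)}\leq\delta,\qquad |\nabla A_m|\leq C,\qquad f(\nabla A_m)\leq E_m+\delta.
\]
In a bad cell let $A_m$ be the constant equal to the mean of $u$. We make these choices in one period and extend them by $A_{m+kl}(x+kl)=A_m(x)+kF^\delta l$, $l\in\Z^3$.

Put $\omega_m=\|u-A_m\|_{L^2(\partial Y_m)}$. The trace inequality $\|v\|^2_{L^2(\partial Y)}\leq C\|v\|_{L^2(Y)}\|v\|_{W^{1,2}(Y)}$ gives $\omega_m\leq C\delta^{1/2}(1+E_m)^{1/4}$ in good cells. In bad cells $\omega_m\leq C(1+E_m)^{1/2}$. By the Cauchy--Schwarz inequality, $\langle\omega_m\rangle\leq C\delta^{1/4}$.

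If $Y_m$ and $Y_{m'}$ share a face, then $|A_m-A_{m'}|\leq C(\omega_m+\omega_{m'})$ on that face, because the difference is affine. Let $\tilde u$ be the continuous map which is trilinear in each cell and satisfies $\tilde u(m)=A_m(m)$ for $m\in\Z^3$. We compare $\tilde u$ and $A_m$ at the vertices of $Y_m$, passing through adjacent cells, and find
\[
|\nabla\tilde u-\nabla A_m|\leq C\sum_{l\in\{0,1\}^3}\omega_{m+l}\qquad\text{in }Y_m.
\]
The map $\tilde u-F^\delta x$ has period $k$. After rescaling $kY$ to $Y$, Lemma \ref{lemzhang} yields
\[
f(F)\leq\liminf_{\delta\to0}\langle f(\nabla A_m)\rangle\leq\liminf_{\delta\to0}\big(\langle E_m\rangle+\delta+C\delta^{1/2}f(0)\big)=\liminf_{\delta\to0}W^\delta_{\hom}(F^\delta).
\]
Since $Z$ is compact and $f$ is continuous, this proves \eqref{perlow}.
\end{proof}

\begin{remark}
By a diagonal argument, every increasing limit of such functions $f$ is a pointwise limit of densities \eqref{whom}. This includes polyconvex laws that are infinite for $\det F\leq0$, such as compressible neo-Hookean laws normalized by $\min f=f(I)=0$.
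\end{remark}

In the last theorem the soft phase is replaced by holes, and only (W1)--(W3) are assumed. Let $U_h\subset\R^3$ be bounded domains and let $\mu$ be a compactly supported probability measure such that
\[
\sup_{x\in\operatorname{supp}\mu}\dist(x,U_h)\to0.
\]
For rods $\mu$ is the normalized length on the central line, for plates the normalized area on the mid-plane, and for a fixed body the normalized volume. We take $X=L^2(\mu;\R^3)$ and $x^*=\id$, and define admissible functionals as before.

Deformations are now defined on varying sets, and we compare them through their graphs as in \cite{GS16}. For an open set $S$ let $\mu_S$ be the normalized Lebesgue measure on $S$. For $u\in L^2(S)$ and $y\in X$ let $\mathrm d(u,y)$ be the quadratic Wasserstein distance between the measures $(\id,u)_\#\mu_S$ and $(\id,y)_\#\mu$ on $\R^6$. On $X$ itself the analogous distance is bounded by the norm distance and induces the norm topology \cite[Section 3]{GS16}.

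\begin{theorem}\label{thmD}
For every admissible $\cF$ on $L^2(\mu;\R^3)$ there are domains $S_h\subset U_h$ and numbers $\beta_h>0$ such that $E^h(u)=\beta_h\int_{S_h}W(\nabla u)\ud x$ has the following properties.
\begin{enumerate}[(i)]
\item If $u_h\in W^{1,2}(S_h)$ and $\sup_hE^h(u_h)<\infty$, then there are $y_h\in X$ with $\mathrm d(u_h,y_h)\to0$ and $\cF(y_h)\leq E^h(u_h)+o(1)$.
\item If $\cF(y)<\infty$, then there are smooth, orientation preserving embeddings $u_h$ of $\overline{S_h}$ with $\mathrm d(u_h,y)\to0$ and $E^h(u_h)\to\cF(y)$.
\end{enumerate}
In particular $E^h$ $\Gamma$-converges to $\cF$ with respect to $\mathrm d$, whether or not the deformations are required to be injective.
\end{theorem}

\begin{proof}
Choose $y^1,y^2,\dots$ such that the pairs $(y^j,\cF(y^j))$ are dense in the graph of $\cF$ over $\{\cF<\infty\}$. Given $n$, take Lipschitz maps $u^j:\R^3\to\R^3$ with $\|u^j-y^j\|_X\leq n^{-2}$ for $j\leq n$. With $\cF_n$ from \eqref{yosida}, put
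\[
u_z=\id+\sum_{j=1}^nz_j(u^j-\id),\qquad c(z)=\cF_n(u_z),\qquad z\in Z=[-1,1]^n.
\]
The maps $u_z$ have a common Lipschitz constant, and empirical measures are dense in the Wasserstein distance. So for small $h$ there are distinct points $x_1,\dots,x_N\in U_h$ such that, for all $z$, the uniform probability measure $\nu_z$ on the points $(x_a,u_z(x_a))$ is within $1/n$ of $(\id,u_z)_\#\mu$. We let $n=n(h)\to\infty$ slowly enough for this to hold.

We carry out the construction of Section \ref{secmicro} in $U_h$, with $D_a=\{x_a\}$, $w_a(z)=u_z(x_a)-x_a$ and $\delta=1/n$. Let $V^1,\dots,V^n$ be the embeddings from Lemma \ref{lemupper}(b) for $z=e_1,\dots,e_n$. Let $\mathcal N_i\subset U_h$ be a neighbourhood of $K_i$ on which all of them are rigid motions. Choose $\tau\leq1/n$ such that the closed balls $B_a$ of radius $\tau$ around $x_a$ are disjoint and $B_a\subset\mathcal N_{i_a}$.

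The sets $K_i$ have measure zero. Hence we can choose the $O_i$, with $\overline{O_i}\subset\mathcal N_i$ and $B_a\subset O_{i_a}$, so that $\bigcup O_i\setminus\bigcup B_a$ has arbitrarily small volume. We put $S_h=S_r$ and $\beta_h=r^{-2}$.

Let $u$ and $z$ be as in the conclusion of Lemma \ref{lemlower}, or let $u=V^j$ and $z=e_j$. On $B_a$ the root mean square of $u-u_z(x_a)$ is at most $2/n+o(1)$ as $r\to0$. On the remaining set $S'=S_r\setminus\bigcup B_a$ we have
\[
\int_{S'}\big(1+|x|^2+|u|^2\big)\ud x\leq C|S'|+o(1),
\]
where $C$ does not depend on the $O_i$, on $r$ or on $u$. We choose first the $O_i$ and then $r$ so that the right side is small compared with $\sum|B_a|$. Then $(\id,u)_\#\mu_{S_h}$ is within $4/n$ of $\nu_z$, and therefore
\[
\mathrm d(u,u_z)\leq\tfrac5n.
\]

In the first case $\cF_n(u_z)\leq E^h(u)+1/n$. Since $\mathrm d$ and $\cF_n$ are invariant under rigid motions, (i) follows from \eqref{yosida} as in the proof of Theorem \ref{thmB}. It implies the liminf inequality. In the second case $\mathrm d(V^j,y^j)\leq6/n$ and $E^h(V^j)\leq\cF(y^j)+2/n$. A diagonal argument and the liminf inequality give (ii).
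\end{proof}

\section{Appendix}

Here we prove the two auxiliary results used above. The first is a simple case of one-dimensional convex integration with parameters \cite{Gro86}.

\begin{lemma}\label{lemwire}
Let $\gamma:[0,\ell]\to\R^3$ be smooth with $|\gamma'|=1$. Let $R_0,R_1:Z\to\SO$ and $w:Z\to\R^3$ be continuous with $|w|<\ell$, and let $\vartheta>0$. Then there is a continuous map $Z\ni z\mapsto A_z\in C^\infty([0,\ell];\M^3)$ such that
\[
\dist(A_z,\SO)\leq\vartheta,\qquad \int_0^\ell A_z\gamma'\ud s=w(z).
\]
Moreover, $A_z=R_0(z)$ near $0$ and $A_z=R_1(z)$ near $\ell$, on neighbourhoods independent of $z$.
\end{lemma}

\begin{proof}
The compact set $w(Z)/\ell$ lies in a convex polytope whose vertices $t_1,\dots,t_k$ are unit vectors. Triangulating the polytope without new vertices, we can write $w=\ell\sum_j\lambda_jt_j$ with continuous $\lambda_j\geq0$ and $\sum_j\lambda_j=1$. Choose continuous maps $P_j:[0,\ell]\to\SO$ with $P_j\gamma'=t_j$. The set $Z\times[0,\ell]$ is contractible and $\SO$ is path connected. So there is a continuous map
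\[
H:Z\times[0,\ell]\times[0,k+1]\to\SO
\]
which takes the values $R_0(z),P_1(s),\dots,P_k(s),R_1(z)$ when its last argument is $0,1,\dots,k+1$.

For small $\eps>0$ let $\sigma_z:[0,\ell]\to[0,k+1]$ be the following nondecreasing piecewise affine function. It stays at $0$ and at $k+1$ on intervals of length $\eps$. It stays at $j\in\{1,\dots,k\}$ on an interval of length $(\ell-(k+3)\eps)\lambda_j(z)$. It passes from each integer to the next on an interval of length $\eps$. Then $P_z(s)=H(z,s,\sigma_z(s))$ is jointly continuous, and
\[
\Big|\int_0^\ell P_z\gamma'\ud s-w(z)\Big|\leq2(k+3)\eps.
\]
We extend $P_z$ by constants and mollify it in $s$, obtaining $\tilde P_z$. We take the radius of mollification smaller than $\eps/2$ and so small that $|\tilde P_z-P_z|\leq\eps$ for all $z$. Let $\zeta\in C_c^\infty(0,\ell)$ be independent of $\eps$, with $\int\zeta=1$. Then
\[
A_z=\tilde P_z+\zeta\,\Big(w(z)-\int_0^\ell\tilde P_z\gamma'\ud s\Big)\otimes\gamma'
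\]
has the required properties for small $\eps$.
\end{proof}

The second lemma is a periodic form of Zhang's truncation argument \cite{Zha92}.

\begin{lemma}\label{lemzhang}
Let $f:\M^3\to\R$ be quasiconvex and let $F_k\to F$. Let $\varphi_k$ be $\Z^3$-periodic Lipschitz maps, and let $(G_k)$ be bounded in $L^\infty(Y;\M^3)$. If $F_k+\nabla\varphi_k-G_k\to0$ in $L^1(Y)$, then
\[
\liminf_{k\to\infty}\int_Yf(G_k)\ud x\geq f(F).
\]
\end{lemma}

\begin{proof}
Let $M$ bound $|G_k-F_k|$. Then $(|\nabla\varphi_k|-M)_+\to0$ in $L^1(Y)$. Let $A_k$ be the periodic set on which the maximal function of $|\nabla\varphi_k|$ is at most $M+1$. By the weak type estimate on the torus, $|Y\setminus A_k|\to0$. On $A_k$ the map $\varphi_k$ is Lipschitz with constant $C(M+1)$. Its componentwise McShane extension $\tilde\varphi_k$ is periodic and Lipschitz uniformly in $k$, and $\nabla\tilde\varphi_k=\nabla\varphi_k$ a.e.\ in $A_k$. Hence $F_k+\nabla\tilde\varphi_k-G_k$ is bounded and tends to zero in measure. Since $f$ is continuous and quasiconvex,
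\[
\int_Yf(G_k)\ud x=\int_Yf(F_k+\nabla\tilde\varphi_k)\ud x+o(1)\geq f(F_k)+o(1).\qedhere
\]
\end{proof}

\end{document}
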